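\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\pf{\noindent{\bf Proof.}~}
\def\qed{\hfill$\square$\medskip}
\def\Ex{\mathbb E}
\def\Pb{\mathbb P}
\def\ep{\varepsilon}
\def\bj{\mathbf j}
\def\bq{\mathbf q}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}
\begin{document}
\title{Powers of the sum of divisors and the maximal order of their error terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the remainder $E_\kappa(x)$ in the asymptotic formula for
$\sum_{n\le x}(\sigma(n)/n)^\kappa$. For every real $\kappa>2$ we prove,
unconditionally, that the upper and lower limits of
$E_\kappa(x)/(\log\log x)^\kappa$ are $\pm e^{\kappa\gamma}/2$. The best
previous upper bound was larger than $(\log x)^{2\kappa/3}$. The result
extends to $(n/\phi(n))^\kappa$ and to a general class of multiplicative
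functions. For Ramanujan's sum $\sum_{n\le x}\sigma(n)^2$ we obtain the
second main term and the optimal exponent of $\log\log x$ in the remainder.
\end{abstract}

\section{Introduction}

The mean values of the classical arithmetic functions have long been known,
but the true size of the remainders has been found in very few cases. Upper
bounds usually come from exponential sums and lower bounds from special
constructions, and the two rarely meet.

A natural class in which to study this question consists of functions such
as $\sigma(n)/n$ and $\phi(n)/n$, where $\sigma$ is the sum of divisors and
$\phi$ is Euler's function. For these two functions Walfisz~\cite{Wal} used
Vinogradov's method to bound the remainders by $(\log x)^{2/3}$ and
$(\log x)^{2/3}(\log\log x)^{4/3}$ respectively, and Liu~\cite{Liu} later
replaced $4/3$ by $1/3$. Much more is believed to be true. For instance,
Montgomery~\cite{Mon} conjectured the bound $O(\log\log x)$ in the case of
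$\phi$.

Higher powers go back to Ramanujan~\cite{Ram}, who stated that
$\sum_{n\le x}\sigma(n)^2=\frac56\zeta(3)x^3+O(x^2\log^2x)$.
Smith~\cite{Smi} lowered the exponent of the logarithm to $5/3$.
Balakrishnan and P\'etermann~\cite{BP} treated all real powers. For
$\kappa>0$ they obtained an expansion
\[
\sum_{n\le x}\Bigl(\frac{\sigma(n)}n\Bigr)^\kappa
=\mathfrak m x+\sum_{0\le i<\kappa}\mathfrak a_i(\log x)^{\kappa-i}+E_\kappa(x)
\]
together with $O$- and $\Omega$-estimates for the remainder. Their upper
bound, as sharpened by Suzuki~\cite{Suz}, is
\[
E_\kappa(x)\ll(\log x)^{2\kappa/3}(\log\log x)^{\kappa/3},
\]
while the known oscillations have order $(\log\log x)^\kappa$. The problem
left open is to find the true maximal order between these bounds.

We solve this problem for all $\kappa>2$, including the constant:
\begin{equation}\label{main}
\limsup_{x\to\infty}\frac{E_\kappa(x)}{(\log\log x)^\kappa}
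=-\liminf_{x\to\infty}\frac{E_\kappa(x)}{(\log\log x)^\kappa}
=\frac{e^{\kappa\gamma}}2 ,
\end{equation}
where $\gamma$ is Euler's constant. By Gronwall's theorem~\cite{Gro} the
largest jumps of $E_\kappa$ are asymptotic to $(e^\gamma\log\log x)^\kappa$.
Thus the remainder is as small as its jumps allow. For $\kappa=2$ we find the
correct exponent of $\log\log x$, but not the exact order. For $|\kappa|<2$
we get only an upper bound, and Montgomery's conjecture remains open.

The remainder is a sum over integers $d$ of sawtooth functions of $x/d$. We
show that for every large $x$ the terms in which $d$ has a prime factor above
$(\log x)^{1+\ep}$ may be dropped, at a cost of $(\log\log x)^{2+\ep}$. This
resembles Littlewood's approximation of $\zeta(1+it)$ by a short Euler
product~\cite{Lit}, but no hypothesis is needed. Below the range of
Vinogradov's method, the size of $x$ enters through the fact that a nonzero
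integer of size $x^{O(1)}$ has $O(\log x)$ prime factors. To exploit this we
restrict some prime factors of $d$ to small random samples, so that their
reciprocals have a small common denominator.

Several ingredients have precedents. Counting equal sums of reciprocals is
the basis of Karatsuba's method for short Kloosterman sums~\cite{Kar,BG}.
Thin sets with small Fourier coefficients were built from reciprocals of
primes in Ref.~\cite{AIKPS}. The passage from congruences modulo many primes
to a congruence modulo their product is familiar from work on Fourier
uniformity~\cite{MRT,Wsh}.

Sections 3--6 lead to the truncation theorem, and (\ref{main}) is deduced
from it in Section 7.

\section{Definitions and notations}

Let $f$ be a real multiplicative function and put
$g(n)=\sum_{d\mid n}f(d)/d$. We assume that for some $C_0\ge1$ and some real
$\kappa$
\begin{align}
|f(p^j)|&\le C_0\qquad(j\ge1),\label{h1}\\
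f(p)&=\kappa+O(1/p).\label{h2}
\end{align}
Sections 4--6 use only (\ref{h1}). Put
\[
\mathfrak m=\sum_{d\ge1}\frac{f(d)}{d^2},\qquad
\mathfrak c=\prod_p\Bigl(1-\frac1p\Bigr)^\kappa\sum_{j\ge0}\frac{f(p^j)}{p^j}.
\]

Fix $0<\ep<1$. Implied constants may depend on $f$ and $\ep$, and $x$ is
always large. We use the parameters
\begin{gather*}
\lambda=\log x,\qquad \ell=\log\log x,\qquad \eta=\frac{\ep}{2C_0+2},\\
z=2^{\lfloor\ell^\eta\rfloor},\qquad y=\lambda^{1+\ep},\qquad
w=2^{\lfloor\ell^3\rfloor},\qquad Y=\exp(\lambda^{3/4}),
\end{gather*}
so that $z<y<w<Y$.

Write $e(t)=e^{2\pi it}$ and $\psi(t)=\{t\}-\frac12$, and let $\|t\|$ be the
distance from $t$ to the nearest integer. The letters $a,b,p,q,s$ denote
primes, and $P^+(d)$ is the largest prime factor of $d$, with $P^+(1)=1$. The
integer $d$ is $t$-smooth if $P^+(d)\le t$. Our main object is
\[
G(x,t)=\sum_{P^+(d)\le t}\frac{f(d)}d\,\psi\Bigl(\frac xd\Bigr).
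\]

The {\em mass} of a set of integers is the sum of $|f(d)|/d$ over the set. By
Mertens' theorem the $t$-smooth integers have mass $O((\log t)^{C_0})$.
Inserting the factor $(d/x^{1/10})^{1/\log Y}$ gives Rankin's bound
\begin{equation}\label{rankin}
\sum_{d>x^{1/10},\ P^+(d)\le Y}\frac{|f(d)|}d
\ll\lambda^{O(1)}\exp(-\lambda^{1/4}/10)\ll1 .
\end{equation}

We write $p\sim P$ for $P<p\le2P$, and $\langle p\rangle$ for the power of
two with $p\sim\langle p\rangle$. A {\em random prime} $p\sim P$ is uniformly
distributed among the primes of this interval, whose number is
$\asymp P/\log P$. Probability and expectation are denoted by $\Pb$ and $\Ex$.

\begin{dfn}\rm
Let $R_1,\dots,R_r\ge2$ and let $K_1,\dots,K_r$ be positive integers. A
{\em sample} is a family of independent random primes $q_{i,j}\sim R_i$,
where $1\le i\le r$ and $1\le j\le K_i$. Its {\em modulus} is
$Q=\prod_{i,j}q_{i,j}$. For an index $\bj=(j_1,\dots,j_r)$ put
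$\bq_\bj=(q_{1,j_1},\dots,q_{r,j_r})$, and let $n_\bj$ be the product of these
$r$ primes. Thus $n_\bj\mid Q$.
\end{dfn}

Each $\bq_\bj$ has the law of a vector $\bq$ of independent random primes
$q_i\sim R_i$. Hence an average over $\bq$ can be computed by averaging first
over $\bj$ and then over the sample.

We shall use the Schwartz--Zippel lemma~\cite{Sch}. If the variables of a
nonzero polynomial of degree $r$ over a field are independent, and each is
uniform on a set of at least $n$ elements, then the polynomial vanishes with
probability at most $r/n$.

For an integer $H\ge1$ let
\[
\Phi_H(t)=\sum_{|h|<H}\Bigl(1-\frac{|h|}H\Bigr)e(ht)\ll\frac H{1+H^2\|t\|^2}
\]
be the Fej\'er kernel. By Vaaler's theorem~\cite{Vaa} there are coefficients
$v_h\ll1/|h|$ such that, for all real $t$,
\begin{equation}\label{vaaler}
\Bigl|\psi(t)-\sum_{0<|h|<H}v_he(ht)\Bigr|\le\frac{\Phi_H(t)}{2H}.
\end{equation}
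Taking $H=\lceil1/\Delta\rceil$ gives the following statement.

\begin{lem}\label{lpsi}
Let $t$ and $\omega$ be real random variables with $|\omega|\le1$, and let
$\Delta>0$. If $\Ex\,\omega e(ht)\ll\Delta$ and $\Ex\,e(ht)\ll\Delta$ for all
integers $1\le h\le1/\Delta$, then $\Ex\,\omega\psi(t)\ll\Delta^{1/2}$.
\end{lem}

\section{Reduction of the error term to smooth numbers}

This section uses classical methods. The first lemma is a variant of the
expansion in Ref.~\cite{BP}. Put $\rho=|\kappa|+2$ and $D=x\lambda^{-\rho}$.

\begin{lem}\label{lexp}
There are real numbers $\mathfrak a_i$, $0\le i<\kappa$, such that the function
\begin{equation}\label{defE}
E(x)=\sum_{n\le x}g(n)-\mathfrak m x-\sum_{0\le i<\kappa}\mathfrak a_i(\log x)^{\kappa-i}
\end{equation}
satisfies
\begin{equation}\label{ED}
E(x)=-\sum_{d\le D}\frac{f(d)}d\,\psi\Bigl(\frac xd\Bigr)+O(1).
\end{equation}
If $\kappa>0$, then $\mathfrak a_0=-\mathfrak c/(2\Gamma(\kappa+1))$. Moreover,
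$\int_2^xE(t)\,dt\ll x$.
\end{lem}

\pf The Dirichlet series of $f$ is $\zeta^\kappa$ times a Dirichlet series
that converges absolutely to the right of $\frac12$ and equals $\mathfrak c$
at $1$. The Selberg--Delange theorem~\cite[Chapter II.5]{Ten} and partial
summation give
\[
\sum_{d\le t}\frac{f(d)}d=W(\log t)+O((\log t)^{-\rho}).
\]
Here $W(u)$ is a constant plus a finite linear combination of the powers
$u^{\kappa-i}$, $i\ge0$. For $\kappa>0$ its leading term is
$\mathfrak cu^\kappa/\Gamma(\kappa+1)$.

We have $\sum_{n\le x}g(n)=\mathfrak mx-\sum_{d\ge1}f(d)\{x/d\}/d$. The total
variation of $t\mapsto\{x/t\}$ on $[D,\infty)$ is $O(\lambda^\rho)$. Hence
\begin{align*}
\sum_{d\ge1}\frac{f(d)}d\Bigl\{\frac xd\Bigr\}
-\sum_{d\le D}\frac{f(d)}d\,\psi\Bigl(\frac xd\Bigr)
&=\frac{W(\log D)}2+\int_D^\infty\Bigl\{\frac xt\Bigr\}\,dW(\log t)+O(1)\\
&=\frac{W(\lambda)}2+\int_0^{\lambda^\rho}\psi_1(u)W'(\lambda-\log u)\frac{du}u+O(1),
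\end{align*}
where $\psi_1(u)=u$ for $u<1$ and $\psi_1(u)=\psi(u)$ for $u\ge1$.

Expand $W'$ at $\lambda$ by Taylor's formula with $n>|\kappa|$ terms. The
remainder is $O(|\log u|^n/\lambda)$ and contributes $O(1)$. Since $\psi$ has
a bounded primitive, each integral
$\int_0^{\lambda^\rho}\psi_1(u)(\log u)^j\,du/u$ is a constant plus
$O(\ell^j\lambda^{-\rho})$. So, up to $O(1)$, the last display is
$W(\lambda)/2$ plus a fixed linear combination of the derivatives of $W$ at
$\lambda$. This gives (\ref{ED}) and the value of $\mathfrak a_0$.

The integral of $\psi(t/d)$ over any interval is $O(d)$. Integrating
(\ref{ED}) therefore gives
$\int_2^xE(t)\,dt\ll x+\sum_{d\le D}|f(d)|\ll x+D\lambda^{|\kappa|}\ll x$. \qed

We need one consequence of Vinogradov's method, in the form given
in~\cite[Proposition 1.13]{MRSTT}. If $I\subset[P,2P]$ is an interval and
$4\le T\le\exp((\log P)^{7/5})$, then for every fixed $C$
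\begin{equation}\label{vin}
\sum_{p\in I}e(T/p)=\int_Ie(T/t)\frac{dt}{\log t}+O(P(\log P)^{-C}).
\end{equation}
Integration by parts shows that the integral is $O(P^2/T)$.

\begin{lem}\label{lsmooth}
We have $E(x)=-G(x,Y)+O(1)$.
\end{lem}

\pf By (\ref{rankin}) the $Y$-smooth terms of the sum in (\ref{ED}) give
$G(x,Y)+O(1)$. In the other terms write $d=mp$ with $p=P^+(d)>Y$. At a cost
of $O(\lambda^{C_0}/Y)$ we may discard the terms with $p\mid m$ and replace
$f(p)$ by $\kappa$.

For fixed $m$ the prime $p$ then runs over an interval ending at $D/m$. Split
it into $O(\lambda)$ intervals $I\subset[P,2P]$ with $Y\le P\le D/m$. For
$1\le h\le\lambda^\rho$, apply (\ref{vin}) with $T=hx/m\ge P\lambda^\rho$. This
gives $\sum_{p\in I}e(hx/mp)\ll P\lambda^{-\rho}$, and so
$\sum_{p\in I}\psi(x/mp)\ll P\ell\lambda^{-\rho}$ by (\ref{vaaler}). The same
bound holds on subintervals of $I$. By partial summation, the total over all
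$I$ and $m$ is $O(\lambda^{|\kappa|+1-\rho}\ell)=O(1)$. \qed

\section{Integers with many large prime factors}

The next lemma contains all that we use about the size of $x$ from now on.

\begin{lem}\label{ldiv}
Let $2\le P\le Y$, $x^{1/2}\le|T|\le x^3$ and $u\ge1/P$. For a random prime
$p\sim P$,
\[
\Pb(\|T/p\|\le u)\ll u\lambda .
\]
\end{lem}

\pf We may assume $u\le\frac12$. If $\|T/p\|\le u$, then $p$ divides an
integer $n$ with $|n-T|\le2Pu$. There are $O(Pu)$ such integers. None of them
is zero, so each has $O(\lambda/\log P)$ prime factors above $P$. It remains
to divide by the number of primes $p\sim P$. \qed

\begin{lem}\label{ltwo}
Let $w\le B\le A\le Y$ and $1\le r\le\ell^2$. Let $R_i\ge w$ and positive
integers $K_i$ satisfy $\prod_{i\le r}(2R_i)^{K_i}\le B^{1/2}$, and put
$N=K_1\cdots K_r$. Let $a\sim A$, $b\sim B$, $q_i\sim R_i$ be independent
random primes. If $x^{4/5}\le\xi\le x^2$ and $|\alpha|,|\beta|\le1$, then
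\[
\Ex\,\alpha(a,b)\beta(b,\bq)\,e\Bigl(\frac\xi{abq_1\cdots q_r}\Bigr)
\ll\Bigl(\frac\ell N\Bigr)^{1/4}+e^{-\ell^2/20}.
\]
\end{lem}

\pf Take a sample with the parameters $R_i,K_i$, and let $a'$ be an
independent copy of $a$. Put
\[
F(t)=\frac1N\sum_\bj e\Bigl(\frac{tQ}{n_\bj}\Bigr),\qquad
\theta=\frac\xi{bQ}\Bigl(\frac1a-\frac1{a'}\Bigr).
\]
By the Cauchy--Schwarz inequality in $(b,\bq)$, the squared modulus of the
expectation in the lemma is at most $\Ex|F(\theta)|$. Here the average is
over $a,a',b$ and the sample.

Fix the sample. Let $\nu=\lceil\ell\rceil$ and $H=2\nu Q$, so that $H\le B$.
The function $|F|^{2\nu}$ is a trigonometric polynomial of degree at most
$\nu Q$, and its coefficients are bounded by $I=\int_0^1|F(t)|^{2\nu}dt$. For
every integer $h$,
\[
\Ex_{a,a',b}\,e(h\theta)=\Ex_b\bigl|\Ex_a\,e(h\xi/abQ)\bigr|^2\ge0 .
\]
Consequently
\[
\Ex_{a,a',b}|F(\theta)|^{2\nu}\le2I\,\Ex_{a,a',b}\,\Phi_H(\theta).
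\]
The event $a=a'$ contributes $O(H\lambda/A)=O(\lambda)$ to the last
expectation. For fixed $a\ne a'$ we have $\theta=T/b$ with
$x^{1/2}\le|T|\le x^2$. Lemma~\ref{ldiv} with $u=2^j/H$, $j\ge0$, then gives
$\Ex_b\Phi_H(\theta)\ll\sum_{j\ge0}2^{-j}\lambda\ll\lambda$. Thus
\begin{equation}\label{moment}
\Ex_{a,a',b}|F(\theta)|^{2\nu}\le C\lambda I
\end{equation}
with an absolute constant $C$.

By orthogonality, $I$ is the proportion of tuples $(\bj_1,\dots,\bj_{2\nu})$
for which
\[
\sum_{t=1}^\nu\frac1{n_{\bj_t}}-\sum_{t=\nu+1}^{2\nu}\frac1{n_{\bj_t}}=0 .
\]
For a fixed tuple, the left side is a polynomial of degree $r$ in the
independent variables $1/q_{i,j}$. It is the zero polynomial only when the
last $\nu$ indices are a permutation of the first $\nu$. Such tuples form a
proportion at most $(\nu/N)^\nu$. For every other tuple, the Schwartz--Zippel
lemma bounds the probability of vanishing by $O(r\log w/w)\le w^{-1/2}$. So the
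mean of $I$ over the sample is at most $(\nu/N)^\nu+w^{-1/2}$.

Since $(C\lambda)^{1/2\nu}\ll1$, H\"older's inequality and (\ref{moment}) give
\[
\Ex|F(\theta)|\ll(\nu/N)^{1/2}+w^{-1/4\nu}\ll(\ell/N)^{1/2}+e^{-\ell^2/10}.
\]
Taking square roots proves the lemma. \qed

We now choose the sample sizes. For powers of two
$Y\ge B\ge R_1\ge\dots\ge R_r\ge w$ put
\begin{equation}\label{Ki}
K_i=\max\Bigl(1,\Bigl\lfloor\frac{\log B}{20r\log R_i}\Bigr\rfloor\Bigr),\qquad
N=K_1\cdots K_r ,
\end{equation}
with $N=1$ if $r=0$.

\begin{dfn}\rm
A prime is {\em large} if it lies in $(w,Y]$. A $Y$-smooth integer $d$ is
{\em standard} if it has at most $\ell^2$ large prime factors and none of them
is repeated. If these factors are $a>b>q_1>\dots>q_r$, then the {\em spread}
$N(d)$ is the number $N$ in (\ref{Ki}) for $B=\langle b\rangle$ and
$R_i=\langle q_i\rangle$. If $d$ has at most two large prime factors, then
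$N(d)=1$.
\end{dfn}

The $Y$-smooth integers that are not standard have mass at most
\begin{equation}\label{nonst}
\lambda^{O(1)}\bigl(w^{-1}+2^{-\ell^2}\bigr)\ll1 .
\end{equation}
The second term here is obtained by giving each large prime an extra weight $2$.

\begin{lem}\label{lmass}
For fixed $C\ge1$ and $\tau>0$ we have, uniformly in $B$,
\[
\sum_{0\le r\le\ell^2}C^r\sum_{B\ge R_1\ge\dots\ge R_r\ge w}
\frac{N^{-\tau}}{\log R_1\cdots\log R_r}\ll1,
\]
where the $R_i$ run over powers of two. For $\tau=0$ the sum is at most
$\lambda^{O(1)}$.
\end{lem}

\pf Fix $r\ge1$. For powers of two $w\le R\le B$ put
\[
u_R=\frac1{\log R}\min\Bigl(1,\frac{40r\log R}{\log B}\Bigr)^\tau .
\]
Then $K_i^{-\tau}/\log R_i\le u_{R_i}$. Splitting the sum at
$\log R=\log B/(40r)$ gives $\sum_Ru_R\ll\log(r+1)$. Also
$\sqrt r\,u_R\le\ell/\log w\le\frac12$. The inner sum in the lemma is at most
the coefficient of $t^r$ in $\prod_R(1-tu_R)^{-1}$. Evaluating this product
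at $t=\sqrt r$, we bound the coefficient by
\[
r^{-r/2}\exp\bigl(O(\sqrt r\log(r+1))\bigr).
\]
These bounds remain summable over $r$ after multiplication by $C^r$. For
$\tau=0$ the whole sum is at most
$\prod_R(1-C/\log R)^{-1}\le\lambda^{O(1)}$. \qed

Put $N_0=\ell^{48(C_0+1)}$.

\begin{lem}\label{lspread}
The standard integers with $N(d)>N_0$ contribute $O(1)$ to $G(x,Y)$.
\end{lem}

\pf Let $m$ be the $w$-smooth part of $d$. By (\ref{rankin}) we may assume
that $m\le x^{1/10}$. Fix $m$, $r$ and the powers of two $A=\langle a\rangle$,
$B$, $R_1,\dots,R_r$. These determine the $K_i$ and $N$. Fix also those
primes $q_i$ for which $K_i=1$, and let $c$ be the product of $m$ and these
primes. Then $c\le x^{1/10}Y^{\ell^2}\le x^{1/5}$.

At least one $q_i$ remains free. By (\ref{Ki}), the product of $(2R_i)^{K_i}$
over the free indices is at most $B^{1/10}$. The conditions
$Y\ge a>b>q_1>\dots>q_r$ and the factors $f(p)/p$ split into a function of
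$(a,b)$ and a function of $(b,\bq)$. So Lemma~\ref{ltwo} applies with
$\xi=hx/c$ for $1\le h\le e^{\ell^2}$. It applies both to these weights, after
normalization, and to the constant weight $1$.

Now use Lemma~\ref{lpsi} and sum over the fixed primes. The terms with the
given $m,r,A,B,R_i$ contribute
\[
\ll\frac{|f(m)|}m\,\frac{C^r}{\log A\log B\prod_i\log R_i}
\Bigl(\Bigl(\frac\ell N\Bigr)^{1/8}+e^{-\ell^2/40}\Bigr)
\]
for some $C=C(C_0)$. The integers $m$ have mass $O(\ell^{3C_0})$, and
$\sum_{A,B}1/(\log A\log B)\ll\ell^2$. By Lemma~\ref{lmass} with
$\tau=1/16$ and with $\tau=0$, the total is
\[
\ll\ell^{3C_0+2}\bigl(\ell^{1/8}N_0^{-1/16}+\lambda^{O(1)}e^{-\ell^2/40}\bigr)\ll1 .
\]
This proves the lemma. \qed

Let $\mathcal N$ consist of $1$ and of all products $bq_1\cdots q_r$ of large
primes $b>q_1>\dots>q_r$, with $0\le r\le\ell^2$, for which the number $N$ in
(\ref{Ki}) is at most $N_0$. Choose $\tau$ so that $N_0^\tau=\ell^\eta$.
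Lemma~\ref{lmass} and summation over $B$ give
\begin{equation}\label{massN}
\sum_{n\in\mathcal N}\frac{|f(n)|}n\ll\ell^{1+\eta}.
\end{equation}

\section{Integers with several small prime factors}

Lemma~\ref{ltwo} requires all its primes to be large. We now prove an
estimate that needs just one prime above $y/2$, together with a bounded number
of much smaller primes. Put
\[
\delta=\ell^{-12(C_0+1)},\qquad K=\lfloor\ell^{\eta/2}\rfloor .
\]
Fix an integer $k_0$, depending only on $C_0$ and $\ep$, such that
$K^{k_0}\ge\ell^3\delta^{-40}$ for large $x$. Let $k=2k_0$. Throughout this
section
\begin{equation}\label{ranges}
z\le S\le R_i\le w,\qquad R_i^{\ell^\eta}\le A\quad(1\le i\le k),\qquad
y/2\le A\le Y,\qquad x^{4/5}\le\xi\le x^2 .
\end{equation}

Take a sample with the parameters $R_1,\dots,R_k$ and $K_1=\dots=K_k=K$. Call
a prime $s\sim S$ {\em good} for the sample if $s\nmid Q$ and
\[
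\Bigl|K^{-k}\sum_\bj e\Bigl(\frac{u\overline{n_\bj}}s\Bigr)\Bigr|\le2\delta
\qquad\mbox{for all }u\not\equiv0\pmod s .
\]
The bar denotes the inverse modulo $s$.

\begin{lem}\label{lgood}
Each prime $s\sim S$ is good with probability $1-O(z^{-1/10})$.
\end{lem}

\pf First replace the residues $\overline{q_{i,j}}$ by independent variables
$X_{i,j}$ that are uniform on $\mathbb F_s^\times$. Let $L=K^{k_0}$. Let
$V_1,\dots,V_L$ be the products of one variable from each of the first $k_0$
rows. Let $V'_1,\dots,V'_L$ be the corresponding products for the last $k_0$
rows. Put
\[
F(u)=\frac1L\sum_{i\le L}e(uV_i/s),\qquad
\mathcal B=\{u\in\mathbb F_s^\times:|F(u)|>\delta\}.
\]

Let $\nu=\lfloor\log s/(20\log(1/\delta))\rfloor$. For large $x$ we have
$1\le\nu\le\ell^3<s$, $\delta^{2\nu}\ge s^{-1/10}$ and $\delta^{40\nu}\le1/s$.
The mean of $|F(u)|^{2\nu}$ over $u\in\mathbb F_s$ is the proportion of tuples
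of indices with
\[
V_{i_1}+\dots+V_{i_\nu}=V_{i_{\nu+1}}+\dots+V_{i_{2\nu}} .
\]
The tuples whose two halves are permutations of each other form a proportion
at most $(\nu/L)^\nu\le\delta^{40\nu}\le1/s$. For any other tuple, the
difference of the two sides is a nonzero polynomial of degree $k_0$ over
$\mathbb F_s$, because $\nu<s$. It vanishes with probability at most
$k_0/(s-1)$. Hence
\[
\Ex|\mathcal B|\le\delta^{-2\nu}\,\Ex\sum_u|F(u)|^{2\nu}\ll s^{1/10},
\]
and $|\mathcal B|\le s^{1/4}$ with probability $1-O(s^{-3/20})$.

Suppose that $|\mathcal B|\le s^{1/4}$. For $i\ne j$ the ratio $V'_i/V'_j$ is
uniform on $\mathbb F_s^\times$ and independent of $\mathcal B$. So, outside
an event of probability $O(L^2s^{-1/2})=O(s^{-1/3})$, none of these ratios is
a quotient of two elements of $\mathcal B$. In that case, for each $u\ne0$, at
most one of the residues $uV'_j$ lies in $\mathcal B$. Therefore
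\[
\Bigl|\frac1{L^2}\sum_{i,j}e(uV_iV'_j/s)\Bigr|
\le\frac1L\sum_j|F(uV'_j)|\le\delta+\frac1L\le2\delta .
\]
Thus the required inequality fails with probability $O(z^{-3/20})$ in the
uniform model.

We return to the sample. Since $s\le2R_i\le2w$, the prime $q_{i,j}$ falls in
any given class modulo $s$ with probability at most $C\ell^3/s$. So $s\mid Q$
has probability $O(K\ell^3/z)$. On the complementary event, the joint law of
the residues $\overline{q_{i,j}}$ is at most $(C\ell^3)^{kK}=z^{o(1)}$ times
the uniform law. The lemma follows. \qed

Put $U=\min(A,\exp(\ell^4))$, and write $m_a=\lfloor\xi/a\rfloor$.

\begin{lem}\label{lclass}
Let $M$ and $n$ be integers with $U^2\le M\le U^3$. For a random prime
$a\sim A$,
\[
\Pb(m_a\equiv n\bmod M)\ll\lambda/U .
\]
\end{lem}

\pf By Dirichlet's theorem there is an integer $1\le v\le U$ with
$\|vn/M\|\le1/U$. The congruence implies $\|\xi/(aM)-n/M\|<1/M$, and hence
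\[
\Bigl\|\frac{v\xi/M}a\Bigr\|\le\frac1U+\frac UM\le\frac2U .
\]
Since $x^{1/2}\le v\xi/M\le x^3$ and $U\le A$, Lemma~\ref{ldiv} applies. \qed

\begin{lem}\label{lone}
Assume (\ref{ranges}). Let $a\sim A$, $s\sim S$, $q_i\sim R_i$ be independent
random primes. If $|\alpha|,|\beta|\le1$, then
\[
\Ex\,\alpha(a)\beta(s,\bq)\,e\Bigl(\frac\xi{asq_1\cdots q_k}\Bigr)\ll\delta^{1/2}.
\]
\end{lem}

\pf The expectation is the mean over the sample of
\[
Z=\Ex_{s,\bj}\,\beta(s,\bq_\bj)\,\Ex_a\,\alpha(a)\,e\Bigl(\frac\xi{asn_\bj}\Bigr).
\]
Fix the sample, and divide the primes $a\sim A$ into at most $Q$ cells
according to the residue of $m_a$ modulo $Q$. Choose $a$ at random, and then
choose $a'$ uniformly in the cell of $a$. The pair $(a,a')$ is independent of
$s$ and $\bj$. The Cauchy--Schwarz inequality, applied in $s$, $\bj$ and the
cell, gives
\[
|Z|^2\le\Ex_{s,a,a'}\Bigl|\Ex_\bj\,e\Bigl(\frac{\xi/a-\xi/a'}{sn_\bj}\Bigr)\Bigr| .
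\]
Here $m_a-m_{a'}=tQ$ for an integer $t$, and $\xi/a-\xi/a'$ differs from $tQ$
by less than $1$. If $s\nmid Q$, the integer $Q/n_\bj$ is congruent to
$Q\overline{n_\bj}$ modulo $s$. The exponential then equals
$e(tQ\overline{n_\bj}/s)+O(1/z)$. By the definition of a good prime,
\begin{equation}\label{Z}
|Z|^2\ll\delta+\Pb_s(s\mbox{ is not good})+\Pb_{s,a,a'}(s\mid m_a-m_{a'}).
\end{equation}

Call the pair $(a,a')$ {\em resonant} if $m_a-m_{a'}$ is divisible by a
proportion at least $\delta$ of the primes $s\sim S$. The last term of
(\ref{Z}) is at most $\delta$ plus the probability of resonance. We show that
this probability is $O(\delta)$ for every sample.

Let $J=\lceil2\log U/\log S\rceil$. By (\ref{ranges}) we have
$S\le R_i\le U^{\ell^{-\eta}}$, and $\log S\gg\ell^\eta$. It follows that
\begin{equation}\label{small}
Q=U^{o(1)},\qquad(2/\delta)^J=U^{o(1)},\qquad(2S)^J\le U^3 .
\end{equation}
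Let $M$ be the product of $J$ distinct primes $s\sim S$, chosen uniformly and
independently of $(a,a')$. Then $U^2\le M\le U^3$. The number of primes
$s\sim S$ exceeds $2J/\delta$, since $J\ll\ell^4$ and $S\ge z$. Hence, for a
fixed resonant pair, $M$ divides $m_a-m_{a'}$ with probability at least
$(\delta/2)^J$.

On the other hand, fix $M$. If $a$ lies in a cell of probability $\pi_0$, then
by Lemma~\ref{lclass} the conditional probability that
$m_{a'}\equiv m_a\pmod M$ is $O(\lambda/(U\pi_0))$. Summing over the cells,
\[
\Pb_{a,a'}(M\mid m_a-m_{a'})\ll Q\lambda/U .
\]
Compare the two estimates, and use (\ref{small}) and
$U\ge\lambda^{1+\ep}/2$. We obtain
\[
\Pb((a,a')\mbox{ is resonant})\ll(2/\delta)^JQ\lambda/U
=\lambda U^{-1+o(1)}\ll\lambda^{-\ep/2}\ll\delta .
\]

Finally, average (\ref{Z}) over the sample. By Lemma~\ref{lgood} this gives
$\Ex|Z|^2\ll\delta$, which proves the lemma. \qed

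\section{Truncation at the primes below $(\log x)^{1+\ep}$}

Let $\mathcal D$ be the set of standard integers $d$ with $N(d)\le N_0$ and
$P^+(d)>y$. For a prime $a$, let $\mathcal I(a)$ be the set of primes
$z<p\le w$ with $\langle p\rangle^{\ell^\eta}\le\langle a\rangle$. Call
$d\in\mathcal D$ {\em regular} if no prime above $z$ divides it twice and it
has at least $k+1$ prime factors in $\mathcal I(P^+(d))$.

\begin{lem}\label{lirr}
The elements of $\mathcal D$ that are not regular have mass $O(\ell^{2+\ep})$.
\end{lem}

\pf The product of the large prime factors of $d\in\mathcal D$ is either $1$
or a prime times an element of $\mathcal N$. By (\ref{massN}) these products
have mass $O(\ell^{2+\eta})$. So the $d\in\mathcal D$ divisible by $p^2$ for
some $z<p\le w$ have mass $O(\ell^{3C_0+3}/z)=O(1)$.

Write each of the other non-regular $d$ as $amn$, where $a=P^+(d)$, $m$ is
$w$-smooth and $n\in\mathcal N$. Fix $a$ and put $t=\min(a,w)$. A prime factor
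of $m$ outside $\mathcal I(a)$ is either at most $z$ or lies in
$((t/2)^{\ell^{-\eta}},t]$. The sum of the reciprocals of all such primes is
at most $2\eta\log\ell+O(1)$. Besides these, $m$ has at most $k$ prime factors
in $\mathcal I(a)$. Hence the possible $m$ have mass
$O(\ell^{2C_0\eta}(\log\ell)^k)$. Summing over $a$ and $n$ gives
\[
\ell\cdot\ell^{1+\eta}\cdot\ell^{2C_0\eta}(\log\ell)^k\ll\ell^{2+\ep},
\]
since $(2C_0+1)\eta<\ep$. \qed

\begin{lem}\label{lreg}
The regular integers contribute $O(1)$ to $G(x,Y)$.
\end{lem}

\pf Write a regular integer uniquely as $d=casq_1\cdots q_k$. Here $a=P^+(d)$,
and $s<q_1<\dots<q_k$ are the $k+1$ smallest prime factors of $d$ above $z$.
These $k+1$ primes lie in $\mathcal I(a)$. By (\ref{rankin}) we may assume that
$c\le x^{1/10}$.

Fix values of $c$, $A=\langle a\rangle$, $S=\langle s\rangle$ and
$R_i=\langle q_i\rangle$ that occur for some regular integer. Since $w$ is a
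power of two, the conditions that $d$ is standard and that $N(d)\le N_0$
depend only on $c$ and $A$. The remaining conditions are
\[
\max(y,P^+(c))<a\le Y,\qquad s<q_1<\dots<q_k,
\]
and that $c$ has no prime factor in $(z,q_k]$. Together with the factors
$f(p)/p$, they split into a function of $a$ and a function of $(s,\bq)$.

The inequalities (\ref{ranges}) hold with $\xi=hx/c$ for $1\le h\le1/\delta$.
By Lemmas~\ref{lone} and~\ref{lpsi}, the terms with the given $c,A,S,R_i$
contribute
\[
\ll\frac{|f(c)|}c\,\frac{\delta^{1/4}}{\log A\log S\prod_i\log R_i}.
\]
Each $c$ is a $w$-smooth integer times an element of $\mathcal N$, so the
integers $c$ have mass $O(\ell^{3C_0+1+\eta})$. The sum over $A$, $S$ and the
$R_i$ gives a factor $O(\ell(\log\ell)^{k+1})$. The total is
$O(\ell^{3C_0+3}\delta^{1/4})=O(1)$. \qed

Estimate (\ref{nonst}) and Lemmas~\ref{lspread}, \ref{lirr} and~\ref{lreg}
account for every $d$ with $y<P^+(d)\le Y$. Together they give the truncation
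theorem.

\begin{thm}\label{ttrunc}
Let $f$ be a real multiplicative function bounded on the prime powers, and let
$0<\ep<1$. Then for all large real $x$
\[
G\bigl(x,\exp((\log x)^{3/4})\bigr)=G\bigl(x,(\log x)^{1+\ep}\bigr)
+O\bigl((\log\log x)^{2+\ep}\bigr).
\]
\end{thm}

\section{The maximal order and Ramanujan's sum}

We assume (\ref{h2}) again, and $E(x)$ is the remainder (\ref{defE}).

\begin{thm}\label{tmain}
Let $f$ satisfy (\ref{h1}) and (\ref{h2}). If $f\ge0$ and $\kappa>2$, then
\[
\limsup_{x\to\infty}\frac{E(x)}{(\log\log x)^\kappa}
=-\liminf_{x\to\infty}\frac{E(x)}{(\log\log x)^\kappa}
=\frac{\mathfrak c\,e^{\kappa\gamma}}2 .
\]
Without the assumption $f\ge0$, we have $E(x)\ll(\log\log x)^{|\kappa|}$ if
$|\kappa|>2$, and $E(x)\ll(\log\log x)^{2+\ep}$ for every $\ep>0$ if
$|\kappa|\le2$.
\end{thm}

\pf Lemma~\ref{lsmooth}, Theorem~\ref{ttrunc} and the inequality
$|\psi|\le\frac12$ give
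\[
|E(x)|\le\frac12\prod_{p\le y}\sum_{j\ge0}\frac{|f(p^j)|}{p^j}+O(\ell^{2+\ep}).
\]
The product is $O(\ell^{|\kappa|})$, which proves the last two assertions.

Now let $f\ge0$ and $\kappa>2$, and take $\ep<\kappa-2$. By Mertens' theorem
the product is asymptotic to $\mathfrak c\,(e^\gamma(1+\ep)\ell)^\kappa$. Since
$\ep$ is arbitrarily small,
\begin{equation}\label{upper}
|E(x)|\le\bigl(\tfrac12\mathfrak c\,e^{\kappa\gamma}+o(1)\bigr)(\log\log x)^\kappa .
\end{equation}
Let $n=\prod_{p\le t}p^{\lfloor\log t\rfloor}$ and let $t\to\infty$. Then
$\log\log n=(1+o(1))\log t$, and
\[
E(n)-E(n-0)=g(n)=\prod_{p\le t}\ \sum_{0\le j\le\log t}\frac{f(p^j)}{p^j}
=\bigl(\mathfrak c\,e^{\kappa\gamma}+o(1)\bigr)(\log\log n)^\kappa .
\]
This jump is asymptotically twice the bound (\ref{upper}). Hence $E(n)$ and
$-E(n-0)$ are both asymptotic to that bound, and the two limits follow. \qed

Table~\ref{tab} lists some functions to which the theorem applies. In each
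case the hypotheses follow from the formula $f(p^j)=p^j(g(p^j)-g(p^{j-1}))$.
For the first row, the mean value theorem gives $f(p^j)=\kappa u^{\kappa-1}$
with $1\le u\le p/(p-1)$. In the other rows $f(p^j)=0$ for $j\ge2$. The first
row is (\ref{main}). The last row is, up to a constant factor, the $\kappa$th
power of the Goldbach singular series of $2n$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|}\hline
$g(n)$&$\limsup\,\pm E(x)/(\log\log x)^\kappa$\\\hline
$(\sigma(n)/n)^\kappa$&$\frac12e^{\kappa\gamma}$\\
$(n/\phi(n))^\kappa$&$\frac12e^{\kappa\gamma}$\\
$\prod_{p\mid n}(1+1/p)^\kappa$&$\frac12(6e^\gamma/\pi^2)^\kappa$\\
$\prod_{p\mid n,\,p>2}\bigl(\frac{p-1}{p-2}\bigr)^\kappa$&
$\frac12\bigl(e^\gamma/(2\Pi_2)\bigr)^\kappa$\\\hline
\end{tabular}
\caption{Maximal orders for $\kappa>2$. Here
$\Pi_2=\prod_{p>2}(1-(p-1)^{-2})$.}\label{tab}
\end{table}

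It remains to pass to the unnormalized sums.

\begin{thm}\label{tsigma}
Let $\kappa>2$. There are constants $\mathfrak m$ and $\mathfrak a'_i$ such
that the remainder in
\[
\sum_{n\le x}\sigma(n)^\kappa=\frac{\mathfrak m\,x^{\kappa+1}}{\kappa+1}
+x^\kappa\sum_{1\le i<\kappa}\mathfrak a'_i(\log x)^{\kappa-i}+\mathcal E_\kappa(x)
\]
satisfies
\[
\limsup_{x\to\infty}\frac{\mathcal E_\kappa(x)}{(x\log\log x)^\kappa}
=-\liminf_{x\to\infty}\frac{\mathcal E_\kappa(x)}{(x\log\log x)^\kappa}
=\frac{e^{\kappa\gamma}}2 .
\]
For $\kappa=2$ and every $\ep>0$,
\[
\sum_{n\le x}\sigma(n)^2=\frac56\zeta(3)x^3-\frac14x^2\log x
+O\bigl(x^2(\log\log x)^{2+\ep}\bigr),
\]
and this remainder is not $o(x^2(\log\log x)^2)$.
\end{thm}

\pf Let $g(n)=(\sigma(n)/n)^\kappa$ with $\kappa\ge2$, so that
$\mathfrak c=1$. Partial summation in (\ref{defE}) gives
\begin{align*}
\sum_{n\le x}\sigma(n)^\kappa={}&\frac{\mathfrak m\,x^{\kappa+1}}{\kappa+1}
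+\sum_{0\le i<\kappa}\mathfrak a_i\int_2^xt^\kappa\,d\bigl((\log t)^{\kappa-i}\bigr)\\
&+x^\kappa E(x)-\kappa\int_2^xt^{\kappa-1}E(t)\,dt+O(1).
\end{align*}
The last integral is $O(x^\kappa)$ by Lemma~\ref{lexp} and an integration by
parts. Repeated integration by parts turns the sum over $i$ into
$x^\kappa\sum_{1\le i<\kappa}\mathfrak a'_i(\log x)^{\kappa-i}+O(x^\kappa)$,
with $\mathfrak a'_1=\mathfrak a_0$. So
$\mathcal E_\kappa(x)=x^\kappa(E(x)+O(1))$, and Theorem~\ref{tmain} applies.

For $\kappa=2$ we have $\mathfrak a_0=-\frac14$. Ramanujan's
identity~\cite{Ram}
\[
\sum_{n\ge1}\frac{\sigma(n)^2}{n^u}
=\frac{\zeta(u)\zeta(u-1)^2\zeta(u-2)}{\zeta(2u-2)}
\]
gives $\mathfrak m=\zeta(3)\zeta(2)^2/\zeta(4)=\frac52\zeta(3)$. The final
assertion holds because the remainder jumps by $\sigma(n)^2$ at $n$, and
$\sigma(n)\gg n\log\log n$ for infinitely many $n$. \qed

\section{Concluding Remarks}

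The exponent $2$ in Theorem~\ref{ttrunc} has a single source. Our argument
finds no cancellation among the products $d=ab$ of two large primes, and for
$\kappa\ne0$ these have mass of order $(\log\log x)^2$. When $\kappa>2$ they
are outweighed by the integers composed of small primes. For $\kappa=\pm1$
they are not. To reach the true order for $\sigma(n)$ and $\phi(n)$ by this
route, one would need estimates for bilinear sums of $e(x/ab)$ over primes
below the range of (\ref{vin}).

Another open question concerns negative $\kappa$. For $\kappa<-2$,
Theorem~\ref{tmain} gives the bound $O((\log\log x)^{|\kappa|})$, which is the
analogue of Montgomery's conjectured upper bound for the powers
$(\phi(n)/n)^{|\kappa|}$. We do not claim that it is sharp. Here $f$ changes
sign and the jumps of the remainder are bounded. By Theorem~\ref{ttrunc}, any
fluctuations of order larger than $(\log\log x)^{2+\ep}$ must come from the
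short sum $G(x,(\log x)^{1+\ep})$.

\end{document}
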